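\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{alg}[theorem]{Algorithm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Graphs with Large Girth and No Leaves\\ Are Reconstructible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph is reconstructible if no other graph has the same multiset of
vertex-deleted subgraphs. We prove that all graphs with minimum degree at least
$2$ and girth at least $1000$ are reconstructible, as are all graphs with at
least three vertices whose girth is sufficiently large in terms of their maximum
degree. We also show that connected $3$-regular graphs with large girth are
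determined by their induced subgraphs on a small fraction of the vertices.
\end{abstract}

\section{Introduction}

Listing the $k$-vertex induced subgraphs of a graph, up to isomorphism and with
multiplicity, produces its {\it $k$-deck}; the entries are {\it cards}. An
$n$-vertex graph is {\it $\ell$-reconstructible} if every graph with the same
$(n-\ell)$-deck is isomorphic to it, and {\it reconstructible} means
$1$-reconstructible. According to the Reconstruction Conjecture of Kelly and
Ulam~\cite{Kel,Ulam}, all graphs with at least three vertices are
reconstructible. Kelly's more general conjecture is that for each $\ell$ all
sufficiently large graphs are $\ell$-reconstructible. See~\cite{DJKLV,KW} for
surveys.

Kelly~\cite{Kel} proved the Reconstruction Conjecture for trees, disconnected
graphs, and regular graphs. Manvel~\cite{Man} proved it for connected graphs
with exactly one cycle, and Bondy~\cite{Bon} for graphs having a cut-vertex and
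no leaves. It remains open for graphs with bounded maximum degree
(see~\cite{GJKMST}). In view of the theorem on trees, it is natural to consider
graphs that are locally trees, but little is known about them. McKay~\cite{McK}
checked by computer the graphs with girth at least $5$ and at most $20$
vertices. Clifton, Liu, Mahmoud, and Shantanam~\cite{CLMS} treated certain
triangle-free graphs with diameter at most $3$.

For smaller cards, M\"uller~\cite{Mul1} showed that almost all graphs are
$(1/2-o(1))n$-reconstructible, and Groenland, Johnston, Scott, and
Tan~\cite{GJST} showed that trees are $(1/9-o(1))n$-reconstructible. On the
other hand, N\'ydl~\cite{Nyd} constructed for each $\varepsilon>0$ arbitrarily
large graphs that are not $\lceil\varepsilon n\rceil$-reconstructible.
Responding to a question of Mohar, Kostochka, Nahvi, West, and
Zirlin~\cite{KNWZ} established $2$-reconstructibility for $3$-regular graphs by
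analyzing their shortest cycles. West and Zhu~\cite{WZ} established it for
strongly regular graphs with at least six vertices. Both arguments rely on
regularity to recognize the neighbors of the deleted vertices.

We show that large girth can take the place of regularity. Our main result
places no restriction on the maximum degree or the number of vertices.

\begin{theorem}\label{main}
Every graph with minimum degree at least $2$ and girth at least $1000$ is
reconstructible.
\end{theorem}

When the degrees are bounded, we can also allow leaves.

\begin{theorem}\label{leaves}
For every $\Delta$ there exists $g$ such that every graph with at least three
vertices, maximum degree at most $\Delta$, and girth at least $g$ is
reconstructible.
\end{theorem}

With minimum degree $3$, much smaller cards suffice. Logarithms have base $2$.

\begin{theorem}\label{small}
Let $G$ be an $n$-vertex graph with minimum degree at least $3$, maximum degree
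$\Delta$, and girth at least $g$, where $g\ge1000$.
\begin{itemize}
\item[\rm(a)] $G$ is $\ell$-reconstructible whenever $\ell\le2^{g/30}$.
\item[\rm(b)] If $G$ is connected, then $G$ is determined by its $k$-deck
whenever $g^42^{-g/24}n\log\Delta\le k\le n$.
\end{itemize}
\end{theorem}

For example, connected $3$-regular graphs with girth at least $1000$ are
$n/2$-reconstructible, and the fraction of the vertices needed in the cards
tends to $0$ exponentially as the girth grows.

The proofs count embeddings, following the approach to edge-reconstruction of
Lov\'asz~\cite{Lov}, M\"uller~\cite{Mul2}, and Nash-Williams~\cite{NW} (see
also~\cite{ACKR}). We identify all vertices by their positions relative to a
small set, an idea familiar from isomorphism testing~\cite{Bab}. Large girth
makes this possible, since a short path is determined by its endpoints. The main
difficulty is that vertices of high degree can give the small set too many
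embeddings. We overcome it by working inside a minimal part of the graph whose
edges to vertices of higher degree are far apart.

We have not optimized the constants. We do not know whether the girth in
Theorem~\ref{leaves} can be made independent of $\Delta$.

\section{Preliminaries}

We write $d(v)$ for the degree of $v$ and call $v$ a {\it $j$-vertex} when
$d(v)=j$. An {\it embedding} of $F$ in $X$ is an isomorphism from $F$ onto an
{\it induced} subgraph of $X$. We often use the fact that two paths with the
same endpoints coincide when both have length less than half the girth.

We need Kelly's Lemma~\cite{Kel} in the following form.

\begin{lemma}\label{kelly}
Let $G$ and $H$ be $n$-vertex graphs with the same $k$-deck, and let $A$ be a
finite set. Consider a condition on maps $A\to V(X)$ that refers only to which
images are equal and which are adjacent. The number of maps that satisfy the
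condition and take at most $k$ distinct values is the same for $X=G$ and $X=H$.
\end{lemma}
\begin{proof}
For $j\le k$, each $j$-vertex induced subgraph lies in $\binom{n-j}{k-j}$ cards,
so $G$ and $H$ have the same $j$-deck. The number of such maps with a given
image depends only on the subgraph induced by that image.
\end{proof}

The next lemma rests on the standard halving argument for witness
sets~\cite{KLRS}, applied repeatedly as in recursive teaching~\cite{DFSZ}.

\begin{lemma}\label{witness}
Let $q\ge1$, and let $\mathcal P$ and $\mathcal P'$ be finite multisets of
binary vectors whose restrictions to any set of at most $q$ coordinates are
equal as multisets. If $\mathcal P$ has at most $2^{q-1}$ distinct members, then
$\mathcal P=\mathcal P'$.
\end{lemma}
\begin{proof}
We use induction on the number of distinct members of $\mathcal P$. The two
multisets have the same size, so we may assume that they are nonempty. Start
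with the set of distinct members of $\mathcal P$. While more than one remains,
choose a coordinate where they do not all agree, and keep those with the less
frequent value there (breaking ties arbitrarily). We obtain a vector $\pi$ that
is distinguished from the other members of $\mathcal P$ by a set $I$ of at most
$q-1$ coordinates.

For any further coordinate $i$, no member of $\mathcal P$ agrees with $\pi$ on
$I$ and differs from it at $i$, so the same holds for $\mathcal P'$. Thus in
both multisets the members agreeing with $\pi$ on $I$ are the copies of $\pi$.
Hence $\pi$ has the same multiplicity in both. Delete its copies and apply the
induction hypothesis.
\end{proof}

\begin{defn}\label{patdef}
Let $G$ have girth more than $2t$, and let $F=G-T$. Suppose that for each
$v\in T$ we have fixed a path $P_v$ through $v$ with length at most $t$,
endpoints in $F$, and internal vertices in $T$. Let $\phi$ be an embedding of
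$F$ in a graph $X$ with girth more than $2t$.

We extend $\phi$ to a partial map $\hat\phi$ on $V(G)$. For $v\in T$, look for
a path in $X$ that joins the images of the endpoints of $P_v$, has the same
length as $P_v$, and has no internal vertex in the image of $\phi$. There is at
most one. If it exists, then $\hat\phi(v)$ is the vertex occupying the position
of $v$ on it.

The {\it pattern} of $\phi$ is a binary vector indexed by the pairs of distinct
vertices of $G$. Its entry for $\{u,v\}$ is $1$ when $\hat\phi(u)$ and
$\hat\phi(v)$ are defined, are distinct, and are adjacent if and only if $u$ and
$v$ are adjacent.
\end{defn}

\begin{lemma}\label{pattern}
In the setting of Definition~\ref{patdef}, suppose that the embeddings of $F$ in
$G$ have at most $2^{q-1}$ distinct patterns. If $|V(F)|+2qt\le k\le|V(G)|$,
then $G$ is determined by its $k$-deck.
\end{lemma}
\begin{proof}
Let $H$ have the same $k$-deck as $G$. Since $k\ge2t$, also $H$ has girth more
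than $2t$. Let $\mathcal P$ and $\mathcal P'$ be the multisets of patterns of
the embeddings of $F$ in $G$ and in $H$.

A set $I$ of at most $q$ coordinates involves at most $2q$ of the paths $P_v$.
The pattern of $\phi$ is $1$ throughout $I$ if and only if $\phi$ can be
supplemented by lists of internal vertices for these paths so that a fixed
condition on equalities and adjacencies holds. The lists are unique when they
exist, and at most $k$ vertices are used in all. By Lemma~\ref{kelly},
$\mathcal P$ and $\mathcal P'$ have equally many members that are $1$ throughout
$I$. By inclusion-exclusion, they have the same restriction to every set of at
most $q$ coordinates.

Now Lemma~\ref{witness} yields $\mathcal P=\mathcal P'$. The inclusion of $F$ in
$G$ has the all-$1$ pattern, so some embedding $\phi$ of $F$ in $H$ also has
that pattern. For this embedding, $\hat\phi$ is an isomorphism from $G$ to $H$.
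\end{proof}

\section{Graphs with No Leaves}

In this section, $G$ is an $n$-vertex graph with minimum degree at least $2$,
girth at least $g$, and no path consisting of three $2$-vertices, where
$g\ge1000$. Degrees are always taken in $G$. Let
\[
m=\left\lfloor\frac{g-41}{24}\right\rfloor,\qquad M=2^m,\qquad h=3m+4,\qquad
r=2h+1.
\]
We have $g>4r+4$ and $m\ge39$. Also
\begin{equation}\label{num}
150r^3m\le M,
\end{equation}
since for $m=39$ the left side is less than $10^{11}<2^{39}$, and it less than
doubles when $m$ increases by $1$.

\begin{defn}
A {\it $D$-piece} is a component of the subgraph of $G$ induced by the vertices
with degree at most $D$, and a {\it piece} is a $D$-piece for some $D$. A
{\it leg} of a piece is an edge with exactly one endpoint in it. That endpoint
is the {\it foot} of the leg, and the degree of the other endpoint is the
{\it color} of the leg. The {\it distance} between two legs is the distance in
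the piece between their feet. A piece is {\it quiet} if any two legs have
distance at least $r$, and any two legs with the same color have distance more
than $2r$.
\end{defn}

The components of $G$ are quiet pieces. Fix any quiet piece $Y$, and let
$N=|V(Y)|$. Each foot in $Y$ belongs to only one leg, and we give it the color
of that leg. We will construct a small set $S\subseteq V(Y)$ and apply
Lemma~\ref{pattern} with $T=V(Y)-S$.

An edge at a vertex $z$ of $Y$ is {\it dead at $z$} if it begins a path from $z$
whose internal vertices (if any) are $2$-vertices in $Y$ and whose last edge is
a leg.

\begin{lemma}\label{growth}
For $z\in V(Y)$, at most one edge is dead at $z$. Every other edge at $z$ begins
at least $M$ paths of length $h$ from $z$ in $Y$.
\end{lemma}
\begin{proof}
Since $2h<r$, at most one foot is within distance $h$ of $z$ in $Y$. If there is
one, then let $R$ be the shortest path to it from $z$ in $Y$, followed by its
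leg. Every path from $z$ that has length at most $h$ and leaves $Y$ begins with
$R$. In particular, a dead edge must be the first edge of $R$.

If $e$ is not dead at $z$, then following $e$ through $2$-vertices leads in at
most three steps to a vertex of $Y$ with degree at least $3$. Continue along a
new edge that is not in $R$. All extensions of this path to length $h$ stay in
$Y$. The number of extensions at least doubles with every three steps, and at
least $3m$ steps remain.
\end{proof}

Thus each ball of radius $h$ in $Y$ has more than $M$ vertices. Hence $N>M$, and
$Y$ has at most $N/M$ legs, because the balls around the feet are disjoint. Call
a vertex of $Y$ {\it special} if it is a foot or is a $2$-vertex at which some
edge is dead. Each leg accounts for at most two special vertices.

Given $S\subseteq V(Y)$, a vertex $z$ of $Y$ is {\it covered} if $z\in S$ or if
two different edges at $z$ begin paths in $Y$ that have length at most $r$ and
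end in $S$. In the latter case the two paths form a path of length at most $2r$
through $z$ with endpoints in $S$, which we call a {\it support} of $z$. A
vertex of $S$ is its own support. We measure progress by
\[
\Psi(S)=M\cdot|\{z\in S\colon z\text{ is special}\}|
+\sum_{u\in V(Y)}\max\{0,\,h+1-\dist_Y(u,S)\},
\]
with $\Psi(\varnothing)=0$. This function is nondecreasing, and
$\Psi(S)\le(h+3)N\le rN$.

\begin{lemma}\label{gain}
If $z$ is not covered by $S$, then
$\Psi(S\cup\{z\})\ge\Psi(S)+M\max\{1,d(z)-2\}$.
\end{lemma}
\begin{proof}
Call an edge at $z$ {\it fresh} if it is not dead at $z$ and begins no path in
$Y$ of length at most $r$ to $S$. There are at least $d(z)-2$ fresh edges. If
$d(z)=2$, then $z$ has a fresh edge or is special. It thus suffices to show that
each fresh edge contributes $M$ to the increase.

Let $u$ be the end of a path of length $h$ in $Y$ that leaves $z$ along a fresh
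edge $e$. A path of length at most $h$ from $u$ to $S$ in $Y$ would avoid $z$,
since $\dist_Y(u,z)=h$ and $z\notin S$. It would then yield a path of length at
most $2h$ from $z$ to $S$ beginning with $e$. Hence $\dist_Y(u,S)>h$, and the
term for $u$ increases from $0$ to $1$. By Lemma~\ref{growth} and the girth,
each fresh edge provides its own $M$ such vertices.
\end{proof}

\begin{alg}\label{alg}
In the first step, put one vertex of $Y$ into $S$. In each later step, apply the
first of the following rules that is available. Stop when none is available.
\begin{enumerate}
\item If a covered vertex $z$ satisfies $\Psi(S\cup\{z\})\ge\Psi(S)+M/2$, then
add to $S$ the vertices of a support of $z$.
\item Suppose that a path $P$ in $Y$ contains an uncovered vertex and either

(i) has length at most $2r+2$ and joins two covered vertices, or

(ii) has length at most $r$ and joins a covered vertex to a foot.

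Add to $S$ the vertices of $P$ and of a support of each covered endpoint of $P$.
\item Among the edges $xy$ of $Y$ with $x$ covered and $y$ uncovered, choose one
that minimizes $d(x)$. Add to $S$ the vertex $y$ and the vertices of a support
of $x$. The {\it cost} of this step is $d(x)$.
\end{enumerate}
\end{alg}

By Lemma~\ref{gain}, every step increases $\Psi$ by at least $M/2$. Hence there
are at most $2rN/M$ steps. Each adds at most $7r$ vertices, so the final set $S$
satisfies
\begin{equation}\label{size}
|S|\le14r^2N/M.
\end{equation}
Since Rules 3 and 1 are unavailable at the end, $S$ covers every vertex of $Y$
and contains every foot. Henceforth $S$ denotes this final set, and $C$ denotes
the product of the costs of the steps that use Rule 3. An embedding of $Y[S]$ in
$Y$ is {\it color-preserving} if it maps each foot to a foot with the same
color.

\begin{lemma}\label{count}
There are at most $C\cdot2^{(14r^2+1)mN/M}$ color-preserving embeddings of
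$Y[S]$ in $Y$.
\end{lemma}
\begin{proof}
To specify such an embedding $\psi$, first choose the set $\psi(S)$. With
$s=14r^2N/M$, there are at most $(\mathrm{e}N/s)^s\le2^{ms}$ choices. Next
choose the image of the first vertex. Since $N>M$, the number of choices is at
most $N\le2^{mN/M}$.

Now follow the steps of the algorithm. The image of a support is determined by
the images of its endpoints, which are already known. The same then holds for
the path in Rule 2(i). In Rule 2(ii), the image of the foot has a known color
and lies within distance $r$ of a known vertex. Since $Y$ is quiet, this
determines the image of the foot and hence that of $P$. In Rule 3, $\psi(y)$ is
a neighbor of $\psi(x)$ in $\psi(S)$. Since $\psi$ is an isomorphism onto an
induced subgraph, there are at most $d(x)$ such neighbors.
\end{proof}

The next two lemmas explain the definition of quiet pieces. In a smallest quiet
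piece, steps with high cost are rare, and the rest of the graph forces $S$ to be
embedded in a copy of that piece.

\begin{lemma}\label{cost}
If $Y$ has the fewest vertices among all quiet pieces, then $\log C\le12rN/M$.
\end{lemma}
\begin{proof}
Fix an integer $t\ge2$. Call a set arising in the algorithm {\it stable} if
Rules 1 and 2 are unavailable for it and every covered vertex having an
uncovered neighbor has degree at least $t$. The stable sets are the final set
and the sets from which a step with cost at least $t$ is taken.

Let $S_1$ and $S_2$ be stable sets, with $S_1$ earlier. We claim that some
vertex $z$ with $d(z)\ge t$ is covered by $S_2$ and not by $S_1$. Let $xy$ be
the edge chosen in the step from $S_1$. If $d(y)\ge t$, then take $z=y$.
Otherwise, let $Z$ be the $(t-1)$-piece containing $y$. Since $d(x)\ge t$, the
piece $Z$ is properly contained in $Y$. Because $Z$ is connected and its
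vertices have degree less than $t$, stability implies that $S_1$ covers no
vertex of $Z$, while $S_2$ covers all vertices of $Z$ and all their neighbors in
$Y$.

By the choice of $Y$, some two legs of $Z$ violate the definition of a quiet
piece. They are not both legs of $Y$. If neither is a leg of $Y$, then they
combine with a shortest path in $Z$ between their feet to form a path $P$ in $Y$
with length at most $2r+2$. If exactly one is a leg of $Y$, then they have
different colors, so their distance is less than $r$. In this case the other leg
begins a path $P$ in $Y$ with length at most $r$ that runs through $Z$ to a foot
of $Y$.

In both cases $P$ contains a vertex of $Z$, which is not covered by $S_1$. Since
Rule 2 is unavailable for $S_1$, some endpoint $z$ of $P$ outside $Z$ is not
covered by $S_1$. Being a neighbor of $Z$, this vertex has degree at least $t$
and is covered by $S_2$. This proves the claim.

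Since Rule 1 is unavailable for $S_2$, Lemma~\ref{gain} yields
\[
\Psi(S_2)+M/2\ge\Psi(S_2\cup\{z\})\ge\Psi(S_1\cup\{z\})
\ge\Psi(S_1)+M\max\{1,t-2\}.
\]
Thus $\Psi(S_2)-\Psi(S_1)\ge Mt/6$, and at most $6rN/(Mt)$ steps have cost at
least $t$. Using $\log d\le2\lfloor\log d\rfloor$ for $d\ge2$, we obtain
\[
\log C\le2\sum_{i\ge1}\frac{6rN}{2^iM}=\frac{12rN}{M}.\qedhere
\]
\end{proof}

Let $T=V(Y)-S$ and $F=G-T$. For $v\in T$, let $P_v$ be the part of a support of
$v$ that extends from $v$ in both directions to the first vertex of $S$.
Definition~\ref{patdef} now applies with $t=2r$.

\begin{lemma}\label{local}
If $Y$ has the fewest vertices among all quiet pieces, then the number of
distinct patterns of embeddings of $F$ in $G$ is at most the number of
color-preserving embeddings of $Y[S]$ in $Y$.
\end{lemma}
\begin{proof}
Choose $D$ so that $Y$ is a $D$-piece, and call a vertex {\it high} if its
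degree exceeds $D$. A {\it copy of $Y$} is a $D$-piece having an isomorphism to
$Y$ under which corresponding vertices have the same multiset of leg colors.

Let $\phi$ be an embedding of $F$ in $G$. Since $S$ contains all feet of $Y$,
every edge at a high vertex lies in $F$. Hence $d(\phi(v))\ge d(v)$ when $v$ is
high. It follows that $\phi$ permutes the high vertices and preserves their
degrees. In particular, every edge at a high vertex is the image of an edge.

Thus $\phi$ maps each $D$-piece $Z$ other than $Y$ into a $D$-piece $Z'$, taking
legs to legs with the same color. Suppose that $Z'$ is a copy of $Y$. Since
$\phi$ does not increase distances, $Z$ is quiet, so it has at least $N$
vertices. Hence $\phi$ maps $Z$ onto $Z'$, and $Z$ is also a copy of $Y$.

Consequently, the union of the $D$-pieces that are not copies of $Y$ is mapped
into itself, and hence onto itself. The copies of $Y$ other than $Y$ are then
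mapped onto distinct copies of $Y$. Exactly one copy $Y'$ remains. It consists
of $\phi(S)$ and the vertices outside the image of $\phi$. Composing $\phi|_S$
with a color-preserving isomorphism from $Y'$ to $Y$ yields a color-preserving
embedding $\psi$ of $Y[S]$ in $Y$.

The paths used to define $\hat\phi$ lie in $Y'$, so $\psi$ determines the domain
of $\hat\phi$ and the entries of the pattern for pairs in $Y$. The entry for any
other pair is $1$ whenever $\hat\phi$ is defined on it, since vertices of $T$
have no neighbors outside $Y$ and vertices outside the image of $\phi$ have no
neighbors outside $Y'$. Thus $\psi$ determines the pattern of $\phi$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{small}]
First let $G$ satisfy the assumptions of this section, and let $Y$ be a quiet
piece with the fewest vertices. By Lemmas~\ref{count}--\ref{local}
and~\eqref{num}, the logarithm of the number of patterns of embeddings of $F$ in
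$G$ is at most
\[
(14r^2m+m+12r)\frac NM\le15r^2m\frac NM\le\frac N{10r}.
\]
Let $q=\lfloor N/(10r)\rfloor+2$. By~\eqref{num}, \eqref{size}, and $N>M$, we
have $|S|+8r\le N/10$. Hence
\[
|V(F)|+4qr\le n-N+|S|+\frac{2N}5+8r\le n-\frac N2 .
\]
By Lemma~\ref{pattern}, $G$ is $\ell$-reconstructible when $\ell\le N/2$. Since
$m\ge(g-64)/24$, we have $N/2>2^{m-1}\ge2^{g/30}$. This proves
Theorem~\ref{small}(a).

It also proves Theorem~\ref{main}, except when $G$ has a path consisting of
three $2$-vertices. In that case, deleting the middle vertex leaves a card with
two $1$-vertices. The $(n-1)$-deck determines the degree list, so in every
reconstruction the missing vertex has degree $2$ and is adjacent to both of
them.

For Theorem~\ref{small}(b), take $Y=G$, so that $F=G[S]$ and there are no feet.
There are at most $2rn/M$ steps, and each cost is at most $\Delta$. By
Lemma~\ref{count}, $F$ has at most $2^b$ embeddings in $G$, where
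$b=15r^2m(\log\Delta)n/M$. With $q=\lfloor b\rfloor+2$,
\[
|S|+4qr\le64r^3m(\log\Delta)\frac nM\le g^42^{-g/24}n\log\Delta,
\]
because $r\le g/4$, $m\le g/24$, and $M\ge2^{g/24}/7$. Again
Lemma~\ref{pattern} applies.
\end{proof}

\section{Graphs with Leaves}

When leaves are present, a long path of $2$-vertices no longer permits immediate
reconstruction, since its remnants in a card can be confused with pendant paths.
We show that in a counterexample to Theorem~\ref{leaves} such paths are rare,
and then we count embeddings in the rest of the graph.

Fix $\Delta\ge3$. Constants implied by $O(\cdot)$ depend only on $\Delta$.
Suppose that $G$ has $n\ge3$ vertices, maximum degree at most $\Delta$, and
girth at least $g$, where $g$ is large, and that $H\not\cong G$ has the same
$(n-1)$-deck. By Theorem~\ref{main} and the results of Kelly and Manvel quoted
in the introduction, $G$ and $H$ are connected, have leaves, and have more edges
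than vertices.

The {\it core} of such a graph is obtained by repeatedly deleting leaves. A
{\it root} is a vertex of the core having a neighbor outside the core. Since $G$
and $H$ share a card obtained by deleting a leaf, they have isomorphic cores
(and hence the same girth), and their numbers of roots differ by at most $1$. By
symmetry, we may assume that $G$ has no more roots than $H$.

Let $\lambda$ be the number of roots of $G$, and let $K$ be the core of $G$. The
graph $K$ is a subdivision of a connected multigraph $Q$ (loops allowed) with
minimum degree at least $3$. Let $\kappa=|V(Q)|$. The subdivided edges of $Q$
are the {\it threads}; there are at most $\Delta\kappa/2$ of them.

In sums over embeddings $\phi$ in $G$ and in $H$, we put $\epsilon(\phi)=1$ for
embeddings in $G$ and $\epsilon(\phi)=-1$ for embeddings in $H$. Our first lemma
is an analogue for pendant trees of M\"uller's bound~\cite{Mul2}; see
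Thatte~\cite{Tha} for related arguments about leaves.

\begin{lemma}\label{roots}
$2^\lambda\le2|\Aut K|$.
\end{lemma}
\begin{proof}
For a root $x$, let $R_x$ be the tree attached to $K$ at $x$, and let
$w(x)=|V(R_x)|-1$. For an embedding $\phi$ of $K$ in $X\in\{G,H\}$, let
$f_x(\phi)$ count the homomorphisms from $R_x$ to $X$ that take $x$ to
$\phi(x)$. For sets $A$ and $B$ of roots, let
\[
a(A,B)=\sum_\phi\epsilon(\phi)\prod_{x\in A}f_x(\phi)
\prod_{x\notin B}f_x(\phi).
\]
Every embedding of $K$ maps it onto the core, so the sum has $2|\Aut K|$ terms.
Hence the matrix $a$ has rank at most $2|\Aut K|$.

Form $G_{A,B}$ from $K$ by attaching a copy of $R_x$ at each $x\in A$ and
another at each root $x\notin B$. This graph has $n+w(A)-w(B)$ vertices, where
$w(A)=\sum_{x\in A}w(x)$. The entry $a(A,B)$ is the signed count of its
homomorphisms to $G$ and $H$ that restrict to embeddings of $K$. By
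Lemma~\ref{kelly}, $a(A,B)=0$ when $w(A)<w(B)$. When $w(A)=w(B)$, the
non-injective homomorphisms cancel, and the injective ones are isomorphisms
because the numbers of edges agree. If also $A\ne B$, then $B-A\ne\varnothing$,
so $G_{A,B}$ has fewer than $\lambda$ roots and $a(A,B)=0$. Finally,
$a(A,A)=|\Aut G|$. Ordering the sets by weight thus makes $a$ triangular with
nonzero diagonal, so its rank is $2^\lambda$.
\end{proof}

An automorphism of $K$ is determined by the image of one vertex of $Q$ and the
way the edges at each vertex of $Q$ are mapped. Hence $|\Aut K|\le2^{O(\kappa)}$
and $\lambda=O(\kappa)$. In each of $G$ and $H$, therefore, only $O(\kappa)$
vertices with degree at least $3$ lie on cycles.

\begin{remark}\label{trace}
A {\it station} of an embedding in $G$ or $H$ is a vertex whose image is not a
$2$-vertex. Suppose that we traverse a tree in the domain, starting at a station
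whose image is known. At a vertex that is not a station, the image can continue
in only one way. Hence the embedding of the tree is determined by recording, at
each station in turn, the images of the incident edges. There are $O(1)$
possibilities at each station.
\end{remark}

A {\it claw} is a subgraph of $G$ that is a subdivision of a star with at least
two edges, has diameter less than $g/2$, and contains all edges of $G$ at its
non-leaf vertices. Its leaves are its {\it ends}, and its other vertices form
its {\it interior}. A claw {\it reappears} under an embedding $\phi$ in $X$ if
some injective homomorphism from the claw to $X$ agrees with $\phi$ on the ends.
The next statement is a version of Nash-Williams' Lemma~\cite{NW}.

\begin{lemma}\label{nw}
Let $C_1,\ldots,C_j$ be claws, with $j\ge1$, such that the interior of each is
disjoint from the others. If $F$ is obtained from $G$ by deleting their
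interiors, then $F$ has an embedding in $G$ or $H$ under which none of them
reappears.
\end{lemma}
\begin{proof}
Let $e_i(\phi)$ count the injective homomorphisms from $C_i$ that agree with
$\phi$ on the ends. By the girth, $e_i(\phi)\in\{0,1\}$. By Lemma~\ref{kelly},
$\sum_\phi\epsilon(\phi)\prod_{i\in A}e_i(\phi)=0$ for each proper subset $A$ of
$\{1,\ldots,j\}$. For the full set, the sum counts maps defined on $V(G)$. The
non-injective maps cancel and the others are isomorphisms, so the sum is
$|\Aut G|$. Hence $\sum_\phi\epsilon(\phi)\prod_{i=1}^j(1-e_i(\phi))\ne0$.
\end{proof}

\begin{lemma}\label{paths}
Let $L\ge8$, and let $P_1,\ldots,P_j$ be paths in distinct threads, each
consisting of $L$ vertices having degree $2$ in $G$. If the graph $J$ obtained
from $K$ by deleting these vertices is connected and contains a cycle, then
$j\log L=O(\kappa)$.
\end{lemma}
\begin{proof}
Choose an internal vertex $v_i$ of each $P_i$; there are $(L-2)^j$ choices. Let
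$F=G-\{v_1,\ldots,v_j\}$. The two components of $P_i-v_i$ are {\it sibling
arms}, and the {\it tip} of each is its vertex adjacent to $v_i$. By
Lemma~\ref{nw}, $F$ has an embedding $\phi$ in some $X\in\{G,H\}$ such that the
images of the tips of sibling arms never have a common neighbor. Call the
vertices and edges of $X$ outside the image of $\phi$ {\it missed}. There are
$j$ missed vertices and $2j$ missed edges, and every missed edge has a missed
endpoint. We will associate with $\phi$ a short record that nearly determines
$v_1,\ldots,v_j$.

We first define the {\it link} of an arm with tip $u$. If $u$ is a station, then
the link has length $0$. Otherwise, leave $\phi(u)$ along its one missed edge,
and continue until reaching a vertex $w$ that is not a missed $2$-vertex; this
path is the link. If $w$ is a $2$-vertex, then its preimage has degree $1$ in
$F$. Thus there are three types of nontrivial links: (i) $w$ is not a
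$2$-vertex, (ii) $w$ is a $2$-vertex and the image of a leaf of $G$, or (iii)
$w$ is a $2$-vertex and the image of the tip of another arm. In case (iii) the
two arms are {\it partners}. Each missed edge is traversed by links at most once
in each direction, so the total length of the links is at most $4j$.

Let $R$ be the tree consisting of a fixed spanning tree of $J$, the arms with
their edges to $J$, and the paths to $J$ from the leaves arising in (ii). This
tree has $O(\kappa)$ stations. Indeed, a station in $K$ has degree at least $3$
in $G$, or is a tip, or is mapped to an endpoint of a missed edge. A station of
$R$ outside $K$ is mapped into a cycle of $X$, formed by a link together with
the images of an arm, a path in $J$, and a path from $J$ to a leaf.

Fix a vertex $x_0$ of $Q$ lying on a cycle in $J$. Its image has degree at least
$3$ and lies on a cycle, so there are $O(\kappa)$ possibilities for it. The
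{\it record} of $\phi$ consists of $X$, the vertex $\phi(x_0)$, the number of
stations on each arm, the type and length of each link, and the following list.
For each station in a depth-first traversal of $R$ from $x_0$, we state which
incident edges belong to $R$ and how they are mapped. (On an arm we state only
whether the arm continues, and along which edge of $X$.) Since $j=O(\kappa)$ and
the recorded numbers have sum $O(\kappa)$, there are $2^{O(\kappa)}$ possible
records.

The {\it anchor} of an arm is its last station, or its neighbor in $J$ if it has
no station. As in Remark~\ref{trace}, the record determines $\phi$ on $J$, on
the paths in $R$ to leaves of $G$, and on each arm as far as its anchor. If the
tip is a station, then we know the number of vertices in the arm. Otherwise we
know the edge along which the image of the arm leaves the image of the anchor,
and we follow it through $2$-vertices of $X$. For type (i), the link ends at the
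first vertex that is not a $2$-vertex. For type (ii), it ends at the first image
of a leaf of $G$ belonging to $R$. In either case, subtracting the length of the
link gives the number of vertices in the arm. For type (iii), the first image of
an anchor that we meet is that of the partner, and we reach it along the edge by
which the partner leaves. Hence we know the partner and the total number of
vertices in the two arms.

Form an auxiliary multigraph on the arms by joining siblings and joining
partners. Its components are paths and cycles. For each edge we know the total
number of vertices in the two arms; for siblings it is $L-1$. A path component
ends at an arm with no partner, so all its arms are determined. In a cycle, all
arms are determined by any one of them.

The link joining two partners contains a missed vertex, and it contains at least
two when the partners are siblings. Hence each cycle accounts for at least two
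missed vertices, and there are at most $j/2$ cycles. Each record therefore
arises from at most $L^{j/2}$ choices of $v_1,\ldots,v_j$. We obtain
$(L-2)^j\le2^{O(\kappa)}L^{j/2}$, and the claim follows from $L-2\ge L^{3/4}$.
\end{proof}

\begin{lemma}\label{few}
For $\eta>0$, there exists $L$ depending only on $\Delta$ and $\eta$ such that,
when $g$ is sufficiently large in terms of $\Delta$ and $\eta$, at most
$\eta\kappa$ threads have length more than $L$.
\end{lemma}
\begin{proof}
Let $L=L_0^2$ for a large integer $L_0$, and call a thread (or edge of $Q$)
{\it long} if its length in $K$ exceeds $L$. Suppose that there are $p$ long
edges and that deleting them from $Q$ leaves $c$ components. Some set of
$b=p-c+1$ long edges can be deleted without disconnecting $Q$.

A long thread has at least $L_0$ roots in its interior or contains a path of
$L_0$ vertices having degree $2$ in $G$. Thus at least $b-\lambda/L_0$ of our
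$b$ threads contain such a path. Since $Q$ has more edges than vertices,
deleting half of the threads of this kind (rounded up) leaves $Q$ connected and
containing a cycle. Lemma~\ref{paths} now yields $b=O(\kappa/\log L_0)$.

Each of the $c$ components that contains a cycle has at least $g/L$ vertices.
Each of the others is a tree and hence contains at least three ends of long
edges. Thus $2p\ge3(c-L\kappa/g)$, which yields $p\le3b+3L\kappa/g$. Choose
$L_0$ and then $g$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{leaves}]
Let $\rho$ be an integer that is large in terms of $\Delta$, and let
$\sigma=2^{-\rho/4}$. By Lemma~\ref{few}, we can choose $L$ and then $g>4\rho L$
so that at most $2^{-\rho}\kappa$ vertices of $Q$ are within distance $2\rho$ in
$Q$ of an end of a thread longer than $L$. Call the other vertices of $Q$
{\it clean}. The ball of radius $\rho$ around a clean vertex is a tree, so each
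edge at that vertex begins at least $2^{\rho-1}$ paths of length $\rho$, with
distinct ends.

Select each vertex of $Q$ independently with probability $2^{-\rho/2}$. Let $Z$
consist of the selected vertices, the vertices that are not clean, and the clean
vertices at which some edge begins no path of length $\rho$ to a selected
vertex. The expected size of $Z$ is at most
\[
\bigl(2^{-\rho/2}+2^{-\rho}+\Delta\exp(-2^{\rho/2-1})\bigr)\kappa
\le2^{-\rho/3}\kappa.
\]
Fix an outcome with $|Z|\le2^{-\rho/3}\kappa$. It has the following property.
\begin{itemize}
\item[$(*)$] For $u\in V(Q)-Z$, any two edges at $u$ lie on a path of length
$2\rho$ in $Q$ with center $u$ and endpoints in $Z$. The corresponding path in
$K$ has length less than $g/2$.
\end{itemize}
Since every vertex is within distance $\rho$ of $Z$, some tree $U$ in $Q$
contains $Z$ and has at most $(2\rho+1)|Z|\le\sigma\kappa$ vertices. Also
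$Z\ne\varnothing$, so $\kappa\ge2^{\rho/3}$, and hence
$1\le\log\kappa\le\sigma\kappa$.

By $(*)$, an automorphism of $K$ is determined by the image of one vertex of $U$
and the way the edges at each vertex of $U$ are mapped. Thus
$|\Aut K|\le2^{O(\sigma\kappa)}$, and Lemma~\ref{roots} yields
$\lambda=O(\sigma\kappa)$.

A {\it site} is a vertex $v$ of $Q$ such that neither $v$ nor any neighbor of
$v$ in $Q$ lies in $U$, and no thread at $v$ contains a root. All but
$O(\sigma\kappa)$ vertices are sites, so there are at least $\kappa/2$ sites.
The threads at a site $v$ form a claw $C_v$. For each neighbor $u$ of $v$ in
$Q$, use $(*)$ to choose a path $P_{v,u}$ with center $u$ that avoids $v$.
Joining each site $v$ to all sites on these paths defines a digraph with
outdegree at most $\Delta(2\rho+1)$. Its underlying graph is
$2\Delta(2\rho+1)$-degenerate, so it has an independent set $T$ with
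\[
|T|\ge\frac{\kappa}{10\Delta\rho}.
\]
The tree $U$ and the paths $P_{v,u}$ for $v\in T$ all avoid $T$. In particular,
$T$ is independent in $Q$. Each of these paths leaves $U$ and returns to it, so
we can fix a vertex $x_0$ of $U$ that lies on a cycle in $Q-T$.

Let $j=\lceil\sigma\kappa\rceil$; note that $j\le2\sigma\kappa\le|T|$. For each
$j$-subset $W$ of $T$, let $F_W$ be obtained from $G$ by deleting the interiors
of the claws $C_v$ for $v\in W$. By Lemma~\ref{nw}, $F_W$ has an embedding
$\phi$ in some $X\in\{G,H\}$ under which none of these claws reappears. Let $U'$
be the subdivision of $U$ in $K$. By $(*)$, the graph $X$ and the restriction of
$\phi$ to $U'$ determine $\phi$ on the ends of $C_v$ for all $v\in T$. They
therefore determine $W$, which is the set of $v\in T$ such that $C_v$ does not
reappear.

It remains to count the possible restrictions. The vertex $\phi(x_0)$ has degree
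at least $3$ and lies on a cycle, so there are $O(\kappa)$ possibilities for it.
At most $\sigma\kappa+\lambda$ vertices of $U'$ have degree at least $3$ in $G$.
The graphs $G$ and $X$ have equally many vertices with degree at least $3$, and
all but at most $(\Delta+1)j$ of those in $G$ still have degree at least $3$ in
$F_W$. Hence at most $(\Delta+1)j$ other vertices of $U'$ are stations. By
Remark~\ref{trace}, there are $2^{O(j)}$ possibilities for $X$ and the
restriction of $\phi$ to $U'$. Thus
\[
\left(\frac{2^{\rho/4}}{20\Delta\rho}\right)^{j}
\le\left(\frac{|T|}{j}\right)^{j}\le\binom{|T|}{j}\le2^{O(j)}.
\]
The implied constant depends only on $\Delta$, so this is false when $\rho$ is
large. Hence $H$ does not exist, and $G$ is reconstructible.
\end{proof}

\end{document}
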